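\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}

\title[The sharp Abresch--Gromoll exponent]
{The Sharp Exponent in the\\ Abresch--Gromoll Finiteness Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For $n\geq4$, a complete $n$-manifold with nonnegative Ricci curvature,
sectional curvature bounded below, and diameter growth $o(r^{1/(n-1)})$
is shown to have finite topological type. A Ricci-positive manifold of
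bounded geometry with diameter growth $O(r^{1/(n-1)})$ and infinite
second Betti number shows that this is optimal. The example is assembled
from lenses of finite flux, and the finiteness statement follows from a
sharp form of the excess inequality.
\end{abstract}
\maketitle

\section{Introduction}

By the soul theorem, a complete noncompact manifold with $\sec\geq0$ has
finite topological type: it is homeomorphic to the interior of a compact
manifold with boundary. Sha and Yang showed that this fails under
$\Ric>0$ \cite{ShaYang}. Abresch and Gromoll recovered finiteness for
$n$-manifolds with $\Ric\geq0$, sectional curvature bounded below, and
diameter growth
\begin{equation}\label{eq:AG-growth}
 o(r^{1/n})
\end{equation}
\cite{AG}. Their tool was the following inequality. Let $\gamma$ be a
minimizing geodesic from $p$ to $q$, and for a point $x$ put
\begin{equation}\label{eq:data}
\begin{gathered}
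 e(x)=d(p,x)+d(q,x)-d(p,q),\\
 h=d(x,\gamma),\qquad s=\min\{d(p,x),d(q,x)\}.
\end{gathered}
\end{equation}
If $\Ric\geq0$ and $h\leq s/2$, then
\begin{equation}\label{eq:AG-excess}
 e(x)\leq8\left(\frac{h^n}{s}\right)^{1/(n-1)}.
\end{equation}
Their work leaves open the optimal exponents in \eqref{eq:AG-growth} and
\eqref{eq:AG-excess}.

Later results vary the hypotheses. Shen treated intermediate Ricci
curvatures \cite{Shen}, Shen and Wei treated small volume growth
\cite{ShenWei}, and Jiang and Yang allowed faster diameter growth when the
negative part of the sectional curvature decays \cite{JiangYang}. Menguy
constructed examples of infinite type with Euclidean volume growth
\cite{MenguyVolume} and with bounded diameter growth
\cite{MenguyDiameter}; the latter show that the sectional bound is
necessary. Inequality \eqref{eq:AG-excess} became a starting point of the
Cheeger--Colding theory \cite{CheegerColding} and was extended to
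nonsmooth spaces by Gigli and Mosconi \cite{GigliMosconi}. Colding and
Naber proved that the excess is of order $h^2/s$ on average
\cite{ColdingNaber}. We know of no earlier improvement of either
exponent under the original hypotheses.

Write $d_p=d(p,\cdot)$, and let $C_r$ be the union of the unbounded
components of $\{d_p>r\}$. We measure diameter growth by
\[
 D(r)=\sup\{\diam\Sigma:\Sigma\text{ is a connected component of }
 \partial C_r\},
\]
with distances taken in $M$. The next theorem determines the optimal
growth condition.

\begin{theorem}\label{thm:main}
Let $n\geq4$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $K>0$ there is $c(n,K)>0$ such that a complete noncompact
$n$-manifold with $\Ric\geq0$, $\sec\geq-K$, and
\[
 \limsup_{r\to\infty}\frac{D(r)}{r^{1/(n-1)}}<c(n,K)
\]
has finite topological type.
\item There is a complete $n$-manifold $M$ with $\Ric>0$, bounded
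sectional curvature, positive injectivity radius, and
\[
 \diam\partial B(p,r)=O(r^{1/(n-1)}),\qquad b_2(M)=\infty.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Abresch and Gromoll measure diameters inside $C_{\zeta r}$ for a fixed
$\zeta<1$. This can only increase $D$, and it changes nothing for large
$r$ in \textup{(ii)}. Thus both assertions also hold with their
definition. In dimension three no growth condition is needed, by Liu's
classification \cite{Liu}.
\end{remark}

\begin{theorem}\label{thm:excess}
On a complete $n$-manifold with $\Ric\geq0$ and $n\geq4$, the quantities
\eqref{eq:data} satisfy, whenever $s>0$,
\begin{equation}\label{eq:sharp}
 e(x)\leq C(n)\left(\frac{h^{n-1}}{s}\right)^{1/(n-2)}.
\end{equation}
In the manifold of Theorem~\ref{thm:main}\textup{(ii)}, the reverse
inequality holds with a positive constant along a sequence of
configurations with $0<h/s\to0$.
\end{theorem}

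The example grows out of the counterexample of Hao and Zhu to Yau's
scalar-curvature conjecture \cite{HaoZhu}. Their lens lengthens the axis
of a thin doubly warped metric, and the concavity of the transverse
profile pays for the resulting loss of Ricci curvature. We use this
mechanism around an axis of codimension $n-1\geq3$. There the stretch can
decay like a Green function, so it carries a finite flux and can be
switched off along the axis. At the center of the lens we attach a
summand by means of Perelman's neck \cite{Perelman}. The repetition of
such attachments along an axis goes back to Perelman and Menguy.

The new point is the cost of one attachment. On an end with
cross-sections of radius $\psi(t)$, a fixed flux is absorbed by a drop of
order $\psi^{1-n}$ in mean curvature. The available mean curvature is of
order $1/t$. Infinitely many attachments are therefore possible once
$\psi^{n-1}$ is a large multiple of $t$.

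For Theorem~\ref{thm:excess}, we smooth a distance function by the heat
flow and follow its gradient lines, two devices taken from
\cite{ColdingNaber}. A large excess at one point then forces an almost
superharmonic function to be large along a whole tube. The proof of
\eqref{eq:AG-excess} uses only a ball, and the passage from the ball to
the tube gains one dimension.

Section~2 constructs the lens. Section~3 places lenses along an end and
proves Theorem~\ref{thm:main}(ii). Section~4 proves
Theorems~\ref{thm:excess} and \ref{thm:main}(i). The quoted gluing and
heat-kernel results are stated in Appendix~\ref{app:tools}.

\subsection*{AI usage}
This paper was produced by an AI model. Its proofs have not been checked
independently.

\section{A lens of finite flux}

In Sections~2 and~3 we put $m=n-2\geq2$ and $r_0=1/(100m)$. We take
$Y=\mathbb{CP}^2$ if $n=4$, and $Y=\Sph^2\times\Sph^{n-2}$ if $n\geq5$.
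Quotients at a collapsed orbit are understood as limits.

\begin{proposition}\label{prop:lens}
There are $\beta>0$, a smooth odd function $a(\rho)$, and a smooth even
function $U(\rho)$ with the following properties on $[0,\infty)$, where
$k=-a''/a$.
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item One has $a'(0)=1$, $\beta/2\leq a'\leq1$, and $k>0$. Moreover,
$k=O(\rho^{-3})$ at infinity.
\item One has $U(0)\leq1/20$, $U(\infty)=0$, and
\[
 U'\leq0,\qquad (a^mU')'\leq0,\qquad U''\leq k.
\]
The flux $a^mU'$ is constant for $\rho\geq3r_0$.
\item Equip $\mathbb R\times\mathbb R^{m+1}$ with
\begin{equation}\label{eq:lens}
 \widehat g=(1+U(\rho))^2dt^2+d\rho^2+a(\rho)^2g_{\Sph^m},
\end{equation}
and let $\mathcal B$ be the closed ball of radius $2r_0$ about the origin.
Then $\mathcal B\#Y$ has a Ricci-positive metric $\widehat g_Y$ equal to
$\widehat g$ near $\partial\mathcal B$.
\end{enumerate}
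\end{proposition}

Choose a smooth even function $k_0$ with $0<k_0\leq2000m$ and
\[
 k_0=1\ \text{ on }[0,r_0],\qquad
 k_0=2000m(r_0/\rho)^3\ \text{ on }[2r_0,\infty).
\]
Let $a_0$ solve $a_0''=-k_0a_0$ with $a_0(0)=0$ and $a_0'(0)=1$. For
$0<\beta<1/2$ and $0<\eta\leq\beta r_0/4$, define
\[
 \Theta(z)=\beta z+(1-\beta)\eta\arctan(z/\eta),\qquad a=\Theta\circ a_0.
\]
We will fix $\beta$ first and $\eta$ afterwards.

\begin{lemma}\label{lem:profile}
The function $a$ satisfies \textup{(L1)}. For $\rho\geq r_0$ one has
$a\leq2\beta\rho$ and $k\geq k_0/2$.
\end{lemma}

\begin{proof}
As long as $a_0\geq0$, concavity gives $a_0\leq\rho$, and hence
\[
 a_0'\geq1-\int_0^\infty\rho k_0\,d\rho\geq1-5000mr_0^2\geq\tfrac12.
\]
Thus $1/2\leq a_0'\leq1$ everywhere. The function $\Theta$ is concave on
$[0,\infty)$, with $\beta\leq\Theta'\leq1$ and
$\Theta\leq\min\{z,\beta z+2\eta\}$. Therefore
\begin{equation}\label{eq:Theta}
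 \frac{\beta z}{\beta z+2\eta}\leq
 \mu_\Theta:=\frac{z\Theta'}{\Theta}\leq1,\qquad
 -\frac{\Theta''}{\Theta}\geq\frac{\eta^2}{(\eta^2+z^2)^2}.
\end{equation}
Also $\Theta''/\Theta=O(z^{-4})$. At $z=a_0(\rho)$ the chain rule gives
\[
 k=\mu_\Theta k_0-\frac{\Theta''}{\Theta}(a_0')^2,
\]
which proves (L1). If $\rho\geq r_0$, then $2\eta\leq\beta z$, so
$\Theta\leq2\beta z$ and $\mu_\Theta\geq1/2$.
\end{proof}

\begin{lemma}\label{lem:stretch}
There is a function $U$ satisfying \textup{(L2)} such that
$1+U=(1+U(0))\cos\rho$ on $[0,2r_0]$.
\end{lemma}

\begin{proof}
Let $0\leq\zeta_0\leq1$ be smooth, equal to one on $[0,2r_0]$ and to zero
on $[3r_0,\infty)$. Put
\[
 J(\rho)=\int_0^\rho\zeta_0\,(a^m\sin)',\qquad
 F(\rho)=1-\int_0^\rho Ja^{-m}.
\]
Then $F=\cos\rho$ on $[0,2r_0]$, and $a^mF'=-J$ is nonincreasing and is
constant beyond $3r_0$. Moreover,
$0\leq J\leq3r_0\,a(\min\{\rho,3r_0\})^m$. Lemma~\ref{lem:profile} gives
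$a(3r_0)/a(\rho)\leq12r_0/\rho$. Since $m\geq2$,
\[
 |F'|\leq3r_0\min\{1,(12r_0/\rho)^2\}.
\]
Hence $F(\infty)\geq1-72r_0^2\geq1/2$. Set $U=F/F(\infty)-1$, so that
$U(0)\leq144r_0^2\leq1/20$.

On $[0,2r_0]$ one has $U''<0$. For $\rho\geq2r_0$, the monotonicity of the
flux and $a'/a\leq1/\rho$ give
\[
 U''\leq\frac m\rho|U'|\leq864m(r_0/\rho)^3\leq\frac{k_0}2\leq k.\qedhere
\]
\end{proof}

With $\tau=(1+U(0))t$, the metric \eqref{eq:lens} takes the form
\[
 \widehat g=d\rho^2+\cos^2\rho\,d\tau^2+a^2g_{\Sph^m}
 \qquad(\rho\leq2r_0).
\]
Its curvature operator has the positive eigenvalues $1$, $k$,
$a'\tan\rho/a$, and $(1-(a')^2)/a^2$. Its orbit space is part of the unit
hemisphere. Let $(\sigma,\varphi)$, $0\leq\varphi\leq\pi$, be polar
coordinates on the orbit space centered at the origin, so that
$\sin\rho=\sin\sigma\sin\varphi$ and $\mathcal B=\{\sigma\leq2r_0\}$.

\begin{lemma}\label{lem:port}
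For fixed $\beta$ and sufficiently small $\eta$, the sphere
$\{\sigma=r_0\}$ has principal curvatures at most $\cot r_0$ and intrinsic
sectional curvatures greater than $\cot^2r_0$.
\end{lemma}

\begin{proof}
For $\sigma\leq r_0$ the orbit radius is $\Theta(\sin\sigma\sin\varphi)$.
The principal curvatures at $\sigma=r_0$ are therefore $\cot r_0$ and
$\mu_\Theta\cot r_0$, and the induced metric is
\begin{equation}\label{eq:port}
 \sin^2r_0\,d\varphi^2+b^2g_{\Sph^m},\qquad
 b=\Theta(z),\quad z=\sin r_0\sin\varphi.
\end{equation}
Denoting arclength derivatives by dots, we have
\[
 -\frac{\ddot b}{b}=-\frac{\Theta''}{\Theta}\cos^2\varphi
 +\frac{\mu_\Theta}{\sin^2r_0}.
\]
Let $\eta\downarrow0$ and use \eqref{eq:Theta}. Where $z\leq\eta^{2/3}$,
the first term tends uniformly to infinity. Where $z\geq\eta^{2/3}$, the
second tends uniformly to $1/\sin^2r_0$. Thus
$\kappa:=\min(-\ddot b/b)>\cot^2r_0$ for small $\eta$. Finally,
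$\dot b^2+\kappa b^2$ equals one at each pole and is nonincreasing toward
the equator. Hence $(1-\dot b^2)/b^2\geq\kappa$ as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lens}]
Only (L3) remains. Take $\nu_Y$ from Proposition~\ref{prop:gluing}(iii).
Choose $\varrho$ and $\beta$ with
\[
 (2\beta)^{m/(m+1)}<\varrho<\min\{\nu_Y,\cos r_0\},
\]
and then choose $\eta$ by Lemma~\ref{lem:port}. Multiply lengths by
$\cot r_0$. The sphere \eqref{eq:port} now has sectional curvatures greater
than one, principal curvatures at most one, distance $\pi\cos r_0$ between
its poles, and orbit radii at most $2\beta$.

Remove $\{\sigma<r_0\}$ and attach the neck of
Proposition~\ref{prop:gluing}(ii). Its free end is round of radius
$\varrho/\lambda$, with principal curvatures $-\lambda$. The punctured
copy of $Y$, scaled to that boundary radius, has principal curvatures
greater than $\nu_Y\lambda/\varrho>\lambda$. Thus
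Proposition~\ref{prop:gluing}(i) smooths both seams without changing the
metric near $\partial\mathcal B$. Undoing the scaling gives $\widehat g_Y$.
\end{proof}

\section{The slabs and the infinite connected sum}

The data of Proposition~\ref{prop:lens} are now fixed, and constants in
this section may depend on them. Put $\mu=\rho a'/a$, so that
$\beta/2\leq\mu\leq1$. The function $\mu$ is smooth and even, $\mu(0)=1$,
and $\rho\mu'=\mu-\mu^2-\rho^2k$. Consequently
\begin{equation}\label{eq:mu}
 \mu',\quad\rho\mu',\quad(1-\mu)/\rho\quad\text{are bounded.}
\end{equation}
Our cross-sections are the following metrics on $\Sph^{n-1}$:
\[
 g_\ell=\ell^2d\xi^2+a(\rho)^2g_{\Sph^m},\qquad
 \rho=\ell\sin\xi,\quad0\leq\xi\leq\pi.
\]

\begin{proposition}\label{prop:end}
There is a complete Ricci-positive metric of bounded curvature on
$\mathbb R^n$, given in polar coordinates by
\[
 g=f(t,\xi)^2dt^2+g_{\psi(t)},
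\]
such that $1\leq f\leq2$, $f(t,\pi)=1$, and $\psi(t)\asymp t^{1/(n-1)}$ at
infinity. If $t_j=100^j$, then in the coordinates
$(t-t_j,\psi(t_j)\xi)$ the metric $g$ converges to $\widehat g$ in
$C^2(\mathcal B)$ as $j\to\infty$.
\end{proposition}

We first transplant the stretch to a cross-section. Fix a smooth
$0\leq\zeta\leq1$ equal to one on $[0,\pi/4]$ and to zero on
$[\pi/3,\pi]$, and define
\[
 U_\ell(\xi)=-\ell\int_\xi^\pi\zeta(\theta)\,U'(\ell\sin\theta)\,d\theta.
\]

\begin{lemma}\label{lem:section}
There is $C_0>0$ such that, for all large $\ell$ and all $\lambda\in[0,1]$,
\[
 0\leq U_\ell\leq\frac1{10},\qquad
 \Delta U_\ell\leq C_0\ell^{1-n},\qquad
 \Ric_{g_\ell}-\lambda\nabla^2U_\ell\geq\frac{\beta}{2\ell^2}g_\ell.
\]
The curvature of $g_\ell$ and the quantities $\nabla U_\ell$,
$\nabla^2U_\ell$, $\partial_\ell U_\ell$, $\partial_\ell^2U_\ell$ are
bounded uniformly in $\ell$, and $U_\ell(0)\to U(0)$.
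\end{lemma}

\begin{proof}
On the support of $\zeta$ one has $\cos\theta\geq1/2$. The substitution
$\rho=\ell\sin\theta$ gives $0\leq U_\ell\leq2U(0)$, and dominated
convergence gives $U_\ell(0)\to U(0)$. For large $\rho$, the function $U'$
is a constant multiple of $a^{-m}$. Hence $U'=O(\rho^{-m})$, and the first
two derivatives of $\rho U'$ are bounded. Differentiation under the
integral now bounds $\partial_\ell U_\ell$ and $\partial_\ell^2U_\ell$.

The meridional and orbital planes have the bounded curvatures
\[
 K_1=k\cos^2\xi+\frac{\mu}{\ell^2},\qquad
 K_2=\frac{1-(a')^2}{a^2}+\frac{\mu^2}{\ell^2}.
\]
The Ricci eigenvalues in the meridional and orbital directions are $mK_1$
and $K_1+(m-1)K_2$. The corresponding eigenvalues of $\nabla^2U_\ell$ are
\[
 \zeta U''\cos\xi+\frac{\zeta'U'}{\ell},\qquad
 \zeta\frac{a'}{a}U'\cos\xi\leq0.
\]
Both are bounded. Where $\zeta'\neq0$ one has $\rho\geq\ell/2$, so
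$|\zeta'U'|/\ell\leq C_0\ell^{1-n}$. Thus (L2) gives
\[
 \Delta U_\ell=\zeta\cos\xi\,\frac{(a^mU')'}{a^m}+\frac{\zeta'U'}{\ell}
 \leq C_0\ell^{1-n}.
\]
Since $U''\leq k$ and $0\leq\zeta\cos\xi\leq m\cos^2\xi$, the two
eigenvalues of $\Ric_{g_\ell}-\lambda\nabla^2U_\ell$ are at least
$m\mu\ell^{-2}-C_0\ell^{1-n}$ and $\mu\ell^{-2}$. The remaining assertion
follows from $n\geq4$ and $\mu\geq\beta/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:end}]
\emph{Step 1. The radius.}
Put $\alpha=(n-2)/(n-1)$, and let $L$ be a large constant. Choose a smooth
function $\psi$, equal to $\sin t$ near zero, with $\psi'>0$ and
$-1\leq\psi''<0$ for $t>0$, such that for large $t$
\[
 \psi'(t)=
 \begin{cases}
 Lt^{-\alpha},&t\notin\bigcup_j[t_j/8,8t_j],\\
 Lt_j^{-\alpha}e^{t_j-t},&|t-t_j|\leq1.
 \end{cases}
\]
A decreasing interpolation exists because $8^\alpha\geq4>e$. By
monotonicity, $\psi'$ is within a factor $64$ of $Lt^{-\alpha}$ for large
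$t$. Hence
\[
 \psi\asymp Lt^{1/(n-1)},\qquad
 \omega:=\psi'/\psi\asymp L^{n-1}\psi^{1-n}
\]
for large $t$, with constants depending only on $n$. Fix $L$ so that
eventually
\begin{equation}\label{eq:budget}
 \omega\geq32C_0\psi^{1-n}.
\end{equation}
Take a cutoff $0\leq\chi\leq1$ supported in $(-1,1)$, equal to one on
$[-1/2,1/2]$, with $|\chi'|\leq3$. For a large $j_0$, set
\[
 f=1+\sum_{j\geq j_0}\chi(t-t_j)\,U_{\psi(t)}(\xi).
\]
We call $\{|t-t_j|\leq1\}$, $j\geq j_0$, the $j$th slab.

\smallskip
\noindent\emph{Step 2. Outside the slabs.}
Here $g=g^0+(a^2-\rho^2)g_{\Sph^m}$, where
$g^0=dt^2+\psi^2g_{\Sph^{n-1}}$ and $\rho=\psi\sin\xi$. This metric is
smooth, also at the origin, since $a^2-\rho^2$ is $\rho^4$ times a smooth
function of $\rho^2$. On the orbit space $dt^2+\psi^2d\xi^2$, whose
curvature is $-\psi''/\psi$, one has
\begin{align*}
 -\frac{\nabla^2a}{a}&=k\,d\rho\otimes d\rho
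 +\mu\operatorname{diag}\left(-\frac{\psi''}{\psi},
 \frac{1-(\psi')^2}{\psi^2}\right),\\
 \frac{1-|\nabla a|^2}{a^2}&=\frac{1-(a')^2}{a^2}
 +\mu^2\frac{1-(\psi')^2}{\psi^2}.
\end{align*}
These three quantities make up the curvature operator of $g$, which is
therefore positive and bounded.

\smallskip
\noindent\emph{Step 3. Inside a slab.}
Lemma~\ref{lem:section} gives $1\leq f\leq2$ and
$|f_t|\leq3/10+O(\psi')\leq1/2$. The slices have unit normal
$N=f^{-1}\partial_t$ and shape operator
\[
 S=\frac\omega f\bigl(\operatorname{Id}-(1-\mu)\Pi\bigr),
\]
where $\Pi$ projects onto the orbits. In the slab $\psi''=-\psi'$, so
$\partial_t\omega=-\omega-\omega^2$. Also $\partial_t\mu=\rho\mu'\omega$
and $|\nabla\Pi|\leq C/\rho$. By \eqref{eq:mu}, the tensors $S$,
$\partial_tS$, and $\nabla S$ are $O(\omega)$; here and below $\nabla$ and
$\Delta$ refer to the slice. The Gauss and Codazzi equations, together with
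\[
 R(\cdot,N)N=-f^{-1}\nabla^2f-f^{-1}\partial_tS-S^2,
\]
show that the curvature is bounded independently of $j$. Combined with
Lemma~\ref{lem:section} and \eqref{eq:budget}, they give, for large $j$,
\begin{align*}
 \Ric(N,N)&=-\frac{\Delta f}{f}
 +\frac{\omega(1+m\mu)}{f^2}\left(1+\frac{f_t}{f}\right)+O(\omega^2)\\
 &\geq-C_0\psi^{1-n}+\frac\omega8+O(\omega^2)\geq\frac\omega{16},\\
 \Ric|_{N^\perp}&=\Ric_{g_\psi}-\frac\chi f\nabla^2U_\psi+O(\omega)
 \geq\frac{\beta}{4\psi^2}g_\psi,\\
 \Ric(N,\cdot)|_{N^\perp}&=\operatorname{div}S-d\tr S=O(\omega).
\end{align*}
We used $\omega=O(\psi^{1-n})=o(\psi^{-2})$. For the same reason, the
square of the mixed term is $o(\omega\psi^{-2})$. Hence $\Ric>0$ in every
slab once $j_0$ is large.

\smallskip
\noindent\emph{Step 4. Convergence to the lens.}
Put $\ell_j=\psi(t_j)$ and $y=\ell_j\xi$. On the $j$th slab,
$\psi-\ell_j\to0$ in $C^2$. For bounded $y$, the slice metric
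\[
 (\psi/\ell_j)^2dy^2+a\bigl(\psi\sin(y/\ell_j)\bigr)^2g_{\Sph^m}
\]
and the function $U_\psi-U_\psi(0)$ depend smoothly on the parameters
$(\psi/\ell_j,1/\ell_j)$, also across $y=0$. At $(1,0)$ they equal
$dy^2+a(y)^2g_{\Sph^m}$ and $U(y)-U(0)$. By Lemma~\ref{lem:section},
$U_{\psi(t)}(0)\to U(0)$ in $C^2$ as a function of $t-t_j$. Since $\chi=1$
on $\mathcal B$, the convergence follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
Fix a cutoff $\phi$ which equals one near $\partial\mathcal B$ and is
supported in a collar where $\widehat g_Y=\widehat g$. For each large $j$,
replace the $j$th copy of $\mathcal B$ by
\[
 \bigl(\mathcal B\#Y,\ \widehat g_Y+\phi\,(g-\widehat g)\bigr).
\]
These metrics agree with $g$ near the boundary and converge to
$\widehat g_Y$ in $C^2$. The resulting manifold $M$ is thus complete and
Ricci positive, with bounded curvature. It is the connected sum of
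$\mathbb R^n$ with infinitely many copies of $Y$, so $b_2(M)=\infty$.

Outside the inserted pieces the metric is uniformly bilipschitz to $g^0$.
Hence unit balls in $M$ have volume bounded below, and the injectivity
radius is positive by \cite{CGT}.

Let $p$ be the origin, and assign the value $t=t_j$ to the $j$th inserted
piece. The half-axis $\xi=\pi$ misses these pieces and has arclength $t$.
Each point $x$ lies within $\pi\psi(t(x))+C$ of the point of this
half-axis with the same value of $t$. On the other hand, $|\nabla t|=1$
outside the slabs, and there are $O(\log t)$ slabs below level $t$. So, for
large $t$,
\[
 t-C\log t\leq d_p\leq t+\pi\psi(t)+C.
\]
On $\partial B(p,r)$ this gives $t=r+O(r^{1/(n-1)})$. Joining two of its
points through the half-axis proves the diameter bound.
\end{proof}

\section{The excess estimate and finite topological type}

We begin with \eqref{eq:sharp}; in its proof $C$ depends only on $n$. Since
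$e(x)\leq2h$, we may scale so that $h=1$ and assume that $\eps=1/s$ is
smaller than a dimensional constant. Let $o\in\gamma$ satisfy $d(o,x)=1$,
and write $B_R=B(o,R)$ and $V=\Vol B_1$. Volume comparison gives
\begin{equation}\label{eq:BG}
 \Vol B_8\leq CV,\qquad
 \Vol B(y,\rho)\geq\rho^nV/C\quad(y\in B_8,\ \rho\leq1).
\end{equation}
Inequalities for Laplacians are meant weakly, and $P_t$ is the heat
semigroup.

\begin{lemma}\label{lem:smoothing}
There are a smooth function $u$ with $|\nabla u|\leq1$ and constants
$c_p,c_q$ such that
\[
 F_p=d_p-u+c_p,\qquad F_q=d_q+u+c_q,\qquad w=1-|\nabla u|^2
\]
have the following properties on $B_6$. One has $|\Delta u|\leq C\eps$ and
$e\leq F_p+F_q$, and each $F\in\{F_p,F_q,w\}$ satisfies
\begin{equation}\label{eq:super}
 F\geq0,\qquad\Delta F\leq C\eps,\qquad\int_{B_6}F\leq C\eps V.
\end{equation}
\end{lemma}

\begin{proof}
Let $b_p=d_p$ where $d_p\geq s/2$, and $b_p=d_p^2/s+s/4$ elsewhere. Define
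$b_q$ in the same way. These functions are $1$-Lipschitz, dominate $d_p$
and $d_q$, and equal them on $B_8$. By Laplacian comparison their
Laplacians are at most $2n\eps$ on all of $M$. Thus
$P_tb_p\leq b_p+2n\eps t$, and likewise for $b_q$.

Put $E=b_p+b_q-d(p,q)\geq0$. From $E(o)=0$ and the identity
$b_p-P_tb_p=E-P_tE-(b_q-P_tb_q)$ we obtain
\begin{equation}\label{eq:two-sided}
 P_tE(o)\leq4n\eps t,\qquad
 -2n\eps t\leq b_p-P_tb_p\leq E+2n\eps t.
\end{equation}
The Gaussian lower bound in Proposition~\ref{prop:heat} gives
$\int_{B_8}E\leq C\eps V$.

Set $u=\int_1^2P_tb_p\,dt$. Then $|\nabla u|\leq1$ and
$\Delta u=P_1(P_1b_p-b_p)$. By the Gaussian bounds there is $T=T(n)$ such
that $H_1(y,\cdot)+|\nabla_yH_1(y,\cdot)|\leq CH_T(o,\cdot)$ for
$y\in B_8$. Hence \eqref{eq:two-sided} yields
\begin{equation}\label{eq:Delta-u}
 |\Delta u|+|\nabla\Delta u|\leq CP_T(E+2n\eps)(o)\leq C\eps
 \qquad\text{on }B_8.
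\end{equation}
Take $c_p=4n\eps$ and $c_q=4n\eps-d(p,q)$. On $B_8$,
\eqref{eq:two-sided} shows that $F_p,F_q\geq0$, and their sum is
$E+8n\eps$. With \eqref{eq:Delta-u}, this proves \eqref{eq:super} for
$F_p$ and $F_q$, even on $B_8$.

Bochner's formula gives
$\Delta w\leq-2\langle\nabla u,\nabla\Delta u\rangle\leq C\eps$. To bound
the integral of $w$, note that $|\nabla d_p|=1$ almost everywhere, so
\[
 w=|\nabla F_p|^2+2\langle\nabla F_p,\nabla u\rangle.
\]
Let $\phi$ be the cutoff of Proposition~\ref{prop:heat} for
$B_6\subset B_8$. Then
\[
 \int\phi\langle\nabla F_p,\nabla u\rangle
 =-\int F_p\operatorname{div}(\phi\nabla u)\leq C\eps V.
\]
Moreover, $A:=\sup_{B_8}F_p\leq C$. Testing $\Delta F_p\leq C\eps$ with
$\phi(A-F_p)$ gives
\[
 \int\phi|\nabla F_p|^2
 \leq C\eps V-\int\bigl(AF_p-\tfrac12F_p^2\bigr)\Delta\phi
 \leq C\eps V.\qedhere
\]
\end{proof}

The next lemma integrates such functions against a measure resembling
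arclength spread over a tube of radius $\delta$.

\begin{lemma}\label{lem:tube}
Let $0<\delta\leq1$. Let $\nu$ be a measure on $\overline{B_3}$ of mass at
most one, with density at most $C\delta^{1-n}/V$, such that
$\nu(B(z,\rho))\leq3\rho$ for all $z$ and all $\rho\geq\delta$. Then every
Lipschitz function $F$ satisfying \eqref{eq:super} obeys
\[
 \int F\,d\nu\leq C\eps\delta^{3-n}.
\]
\end{lemma}

\begin{proof}
Identify $\nu$ with its density, and put $v=\int_0^1P_t\nu\,dt$. Then
$\Delta v=P_1\nu-\nu$ is bounded, so $v\in C^1\cap W^{2,2}_{\rm loc}$. For
$t\leq\delta^2$ we use $P_t\nu\leq C\delta^{1-n}/V$. For
$\delta^2\leq t\leq1$ and $y\in B_6$, the Gaussian bound, \eqref{eq:BG},
and summation over annuli of width $\sqrt t$ give
\[
 P_t\nu(y)\leq\frac{C}{Vt^{n/2}}
 \int\exp\left(-\frac{d(y,z)^2}{Ct}\right)d\nu(z)
 \leq\frac{C}{V}\,t^{(1-n)/2}.
\]
Because $n\geq4$, it follows that
$0\leq v\leq\Lambda:=C\delta^{3-n}/V$ on $B_6$. The Gaussian bounds also
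give $P_1\nu\leq C/V$ on $B_6$ and $|\nabla v|\leq C/V$ on
$B_6\setminus B_4$.

Let $\phi$ be the cutoff for $B_4\subset B_6$. The function
$\phi(\Lambda-v)$ is nonnegative, and its Laplacian is
\[
 \nu-\phi P_1\nu-2\langle\nabla\phi,\nabla v\rangle
 +(\Lambda-v)\Delta\phi\geq\nu-C\Lambda.
\]
Testing $\Delta F\leq C\eps$ with it, we find
\[
 \int F\,d\nu\leq C\eps\Lambda V+C\Lambda\int_{B_6}F
 \leq C\eps\delta^{3-n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:sharp}]
Let $\Phi_t$ be the flow of $-\nabla u$, and put $\Omega=B(x,\delta)$,
where $\delta\leq1$ is chosen below. For $y\in\Omega$, let $T(y)$ be the
largest $T\in[0,1]$ with $\int_0^Tw(\Phi_ty)\,dt\leq\delta$. Define $\nu$ by
\[
 \int F\,d\nu=\frac1{\Vol\Omega}\int_\Omega\int_0^{T(y)}
 F(\Phi_ty)\,dt\,dy.
\]
This measure has mass at most one and is supported in $\overline{B_3}$.

Along the flow, the $1$-Lipschitz function $u$ decreases at rate $1-w$.
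Therefore
\begin{equation}\label{eq:transit}
 t'-t\leq d(\Phi_ty,\Phi_{t'}y)+\delta
 \qquad(0\leq t\leq t'\leq T(y)).
\end{equation}
In particular, $\nu(B(z,\rho))\leq2\rho+\delta$. To estimate the density
at $z$, consider the times $t\in[0,1]$ for which $\Phi_{-t}z\in\Omega$ and
$t\leq T(\Phi_{-t}z)$. If $t<t'$ are two such times, then $y=\Phi_{-t'}z$
and $\Phi_{t'-t}y$ both lie in $\Omega$, so \eqref{eq:transit} gives
$t'-t\leq3\delta$. Since $|\Delta u|\leq C\eps$, the flow distorts volume
by a bounded factor. By \eqref{eq:BG}, the density is at most
$C\delta/\Vol\Omega\leq C\delta^{1-n}/V$.

Lemma~\ref{lem:tube} now gives $C_1=C_1(n)$ with
\[
 \int(F_p+w)\,d\nu\leq C_1\eps\delta^{3-n}.
\]
Choose $\delta=(2C_1\eps)^{1/(n-2)}$, which is at most one for small
$\eps$. The right side equals $\delta/2$, so some $y\in\Omega$ satisfies
\[
 \int_0^{T(y)}(F_p+w)(\Phi_ty)\,dt<\delta.
\]
Maximality forces $T(y)=1$, and then $F_p(\Phi_ty)<\delta$ for some
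$t\leq1$. Up to time $t$ the function $d_p$ decreases by at most $t$,
whereas $u$ decreases by at least $t-\delta$. Hence
$F_p(y)\leq F_p(\Phi_ty)+\delta\leq2\delta$. As $F_p$ is $2$-Lipschitz,
$F_p(x)\leq4\delta$.

The same argument with the flow of $+\nabla u$ gives
$F_q(x)\leq4\delta$. Thus $e(x)\leq8\delta$, which is \eqref{eq:sharp} for
$h=1$.
\end{proof}

The passage from excess to topology follows \cite{AG}. Recall that $x$ is
critical for $d_p$ if every direction at $x$ makes an angle at most $\pi/2$
with some minimizing geodesic to $p$. The noncritical points form an open
set. On it there is a vector field whose flow makes $d_p$ locally the
projection of a topological product \cite{Cheeger}.

\begin{lemma}\label{lem:critical}
Suppose that $\Ric\geq0$ and $\sec\geq-K$. Let $\gamma$ be a ray from $p$,
let $x$ be critical for $d_p$ with $r=d_p(x)\geq1$, and put
$q=\gamma(2r)$. Then
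\[
 e(x)\geq c(K)>0,\qquad d(x,\gamma(r))\geq c(n,K)\,r^{1/(n-1)}.
\]
\end{lemma}

\begin{proof}
Here $s=r$. Choose minimizing geodesics from $x$ to $q$ and to $p$ making
an angle at most $\pi/2$, and let $q',p'$ be their points at distance one
from $x$. Toponogov's theorem gives $d(p',q')\leq2-c(K)$, and the triangle
inequality gives $e(x)\geq2-d(p',q')$. The second estimate follows from
\eqref{eq:sharp} and $h\leq d(x,\gamma(r))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
For a ray $\gamma$ from $p$, let $\Sigma_r$ be the component of
$\partial C_r$ containing $\gamma(r)$. By Lemma~\ref{lem:critical} and the
hypothesis, there is $R$, independent of $\gamma$, such that $\Sigma_r$
contains no critical point for $r\geq R$.

Near a noncritical point of $\partial C_r$, the local product structure
shows that $\partial C_r$ coincides with $\{d_p=r\}$. Thus $\Sigma_r$ is a
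closed topological manifold, open in this level set. It has a neighborhood
$\Sigma_r\times(r-\eta,r+\eta)$ on which $d_p$ is the projection. For $r'$
near $r$, the slice at height $r'$ contains $\gamma(r')$ and so equals
$\Sigma_{r'}$. Hence $W_\gamma=\bigcup_{r\geq R}\Sigma_r$ is a closed set
with frontier $\Sigma_R$, homeomorphic to $\Sigma_R\times[R,\infty)$.

Two such sets are equal or disjoint, and there are finitely many because
the set of rays from $p$ is compact. Suppose that points $x_i\to\infty$ lie
outside all of them. Minimizing geodesics from $p$ to $x_i$ subconverge to
a ray $\gamma$, so some of them meet $W_\gamma$ at distance $R+1$ from $p$.
They cannot cross $\Sigma_R$ afterwards, a contradiction. Thus $M$ is a
compact manifold with finitely many product ends attached.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:excess}]
The manifold of Theorem~\ref{thm:main}(ii) has infinite topological type,
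so $d_p$ has critical points $x_i$ with $r_i=d_p(x_i)\to\infty$. In the
configurations of Lemma~\ref{lem:critical} one has $s=r_i$ and
$e(x_i)\geq c$, while $0<h\leq Cr_i^{1/(n-1)}$. Hence $h/s\to0$ and
$h^{n-1}/s$ is bounded, which gives the reverse inequality.
\end{proof}

\appendix

\section{Gluing and heat-kernel tools}\label{app:tools}

Principal curvatures are taken with respect to the outward normal. Parts
(i) and (ii) below, and part (iii) for $\mathbb{CP}^2$, are due to Perelman
\cite{Perelman}; a detailed proof of (i) is in
\cite[Appendix~A]{HaoZhu}. Part (iii) for products of spheres is the
existence of core metrics \cite{Burdick,Reiser}.

\begin{proposition}\label{prop:gluing}
Let $n=m+2\geq4$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that two Ricci-positive manifolds are glued along isometric
compact boundary components whose second fundamental forms have positive
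definite sum. Then the metric can be made smooth and Ricci positive by a
change in an arbitrarily small neighborhood of the seam.
\item Let $g=d\theta^2+b(\theta)^2g_{\Sph^m}$, $0\leq\theta\leq\pi R$, be a
smooth metric on $\Sph^{m+1}$ with $\sec>1$, and let
$(\max b)^{m/(m+1)}<\varrho<R$. Then, for some $\lambda>0$, the cylinder
$\Sph^{m+1}\times[0,1]$ has a Ricci-positive metric with the following
ends. One is isometric to $g$ and has principal curvatures greater than
one. The other is round of radius $\varrho/\lambda$ and has principal
curvatures $-\lambda$.
\item For $Y$ as in Section~2, the complement of an open disk in $Y$ has a
Ricci-positive metric whose boundary is a unit round sphere with principal
curvatures greater than some $\nu_Y>0$.
\end{enumerate}
\end{proposition}

In the next statement, (i) follows from \cite{LiYau} and the
time-derivative bounds of \cite{Grigoryan}. For (ii) see \cite{vRS}, and
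for (iii) see \cite[Theorem~6.33]{CheegerColding}.

\begin{proposition}\label{prop:heat}
Let $M^n$ be complete with $\Ric\geq0$ and heat kernel $H_t$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item With $d=d(y,z)$ and $C=C(n)$,
\[
 H_t(y,z)\geq\frac{\exp(-Cd^2/t)}{C\Vol B(y,\sqrt t)},\qquad
 H_t(y,z)+\sqrt t\,|\nabla_yH_t(y,z)|
 \leq\frac{C\exp(-d^2/Ct)}{\Vol B(y,\sqrt t)}.
\]
\item The heat semigroup preserves constants and does not increase
Lipschitz constants.
\item For $o\in M$ and $0<R_1<R_2$ there is a smooth function
$0\leq\phi\leq1$, equal to one on $B(o,R_1)$ and compactly supported in
$B(o,R_2)$, with $|\nabla\phi|+|\Delta\phi|\leq C(n,R_1,R_2)$.
\end{enumerate}
\end{proposition}

\end{document}
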